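\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ou}{\overline{u}}
\newcommand{\uu}{\underline{u}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Dynamics of complex polynomial root sets under iterated noisy differentiations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let the roots of a polynomial of degree $N$ sample a compactly supported probability measure $\mu_0$ in the complex plane. The distribution of the roots after $\lfloor tN\rfloor$ differentiations is known to depend on the sampling. We show that a small noise in each differentiation, which may be of size $e^{-o(N)}$, removes this dependence. For every $\mu_0$ and every sampling, the empirical measure of the roots converges almost surely to a measure $\mu_t$, whose normalized logarithmic potential is the viscosity solution of
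$$\partial_t u=\log|\nabla u|.$$
The flow $\mu_0\mapsto\mu_t$ is a weakly continuous semigroup and satisfies a comparison principle. It reduces to free convolution powers on the real line, and to the formula of Hoskins and Kabluchko for rotationally invariant measures. Its potential bounds all limits of exact differentiation from above. The noise cannot be removed: for an explicit measure on a circle, no sampling follows this flow under exact differentiation.
\end{abstract}

\section{Introduction}

Let $\mu_0$ be a probability measure on $\CC$ with compact support. We call \emph{sampling} of $\mu_0$ a sequence of monic polynomials $P_N$ of degree $N$, with all roots in a fixed compact set, such that
$$\frac1N\sum_{P_N(z)=0}\delta_z\underset{N\to\infty}{\longrightarrow}\mu_0$$
weakly. Roots are always counted with multiplicity. Random samplings, for instance i.i.d.\ ones, are covered by conditioning. The problem is to describe the roots of the $\lfloor tN\rfloor$-th derivative of $P_N$, for $t\in(0,1)$.

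For real roots the answer does not depend on the sampling. The limit is the free convolution power $\mu_0^{\boxplus 1/(1-t)}$, dilated by $1-t$ \cite{HK,AGP}. Its evolution was predicted by Steinerberger \cite{S}, who also asked for an analogous equation in the complex plane. For rotationally invariant $\mu_0$, an equation was proposed by O'Rourke and Steinerberger \cite{OS} and solved by Hoskins and Kabluchko \cite{HK}. If $q$ is the quantile function of the modulus under $\mu_0$, the predicted limit is the distribution of
\begin{equation}\label{HK}
\Big(1-\frac tV\Big)\,q(V)\,e^{i\Theta},
\end{equation}
where $V$ and $\Theta$ are independent and uniform on $[t,1]$ and $[0,2\pi)$. This has been proven for polynomials with independent coefficients \cite{HK}, and for roots placed regularly on concentric circles by Galligo, Najnudel and Vu \cite{GNV2}, with improvements in \cite{NV,HP}. The conjecture for i.i.d.\ roots was recently settled by O'Rourke \cite{O} and by Jalowy \cite{J}. Jalowy also treats non-symmetric measures for which a self-consistent equation has a unique solution.

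A candidate for the general equation is easy to find. The functions $u_k=N^{-1}\log|N^{-k}P_N^{(k)}|$ satisfy $u_{k+1}-u_k=N^{-1}\log|\nabla u_k|$, which suggests the Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_t u=\log|\nabla u|.
\end{equation}
This equation appears in \cite{HHJK}, and a holomorphic form of it is proven outside the convex hull of the roots in \cite{MR}. For radial $u$, the function $\Psi=x\,\partial_xu$ then solves the equation $\partial_t\Psi=x\,\partial_x\Psi/\Psi-1$ of \cite{HK,GNV2}. There are two obstacles to a general theory. First, potentials are not smooth, and \eqref{HJ} can have many non-smooth solutions with the same initial value. Second, as emphasized in \cite{GNV2}, the limit depends on the sampling: all roots of the derivatives of $z^N-1$ are at the origin, in contradiction with \eqref{HK}.

In this article we show that both obstacles disappear when the differentiation is slightly noisy. We replace the derivative of a polynomial $f$ with roots $z_j$ by
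$$\sum_j\xi_j\,\frac{f(z)}{z-z_j},$$
where the weights $\xi_j$ are random with mean one. With Gamma weights, this is the randomized derivative of \cite{GNV1,GN}. Its iterates were studied for $o(N/\log N)$ steps in the plane \cite{GNV1}, and for $\lfloor tN\rfloor$ steps on the line \cite{GN}. Our main example is $\xi_j=1+\sigma_Ng_j$ at every step, with complex Gaussian variables $g_j$ and $e^{-o(N)}\le\sigma_N\le1$. Gamma weights are also allowed, at $o(N)$ of the steps. We prove that the roots then have a deterministic limit for \emph{every} $\mu_0$ and \emph{every} sampling, and that the noise selects the viscosity solution of \eqref{HJ}. No symmetry, regularity or independence of the roots is assumed, and the result holds for all $t<1$, including after the formation of singularities.

In Section \ref{sec2}, we give the comparison principle which replaces the order of the real line. In Section \ref{sec3}, we define the noisy dynamics and prove a priori estimates. Section \ref{sec4} contains the main result, Theorem \ref{main}, and its proof. In Section \ref{sec5}, we discuss the method and related work. In Section \ref{sec6}, we identify the flow in the rotationally invariant and real cases. We also show there that it can differ from every limit of exact differentiation, and that the condition on $\sigma_N$ is sharp.

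\section{Viscosity solutions and comparison in the complex plane}\label{sec2}

We write $D(z,r)$ for the open disc, $U_\nu(z)=\int\log|z-w|\,d\nu(w)$ for the logarithmic potential of a measure $\nu$, and
$$c(t)=\int_0^t\log(1-s)\,ds\in[-1,0].$$
The mean of a subharmonic function $v$ on the circle $\partial D(z,r)$ is denoted by $M_v(z,r)$, so that
$$M_{U_\nu}(z,r)=\int\log\max(r,|z-w|)\,d\nu(w).$$
The means of $v$ on circles and on discs decrease to $v(z)$ as $r\to0$. In particular, if $v$ is almost everywhere larger than a continuous function on an open set, the same holds everywhere on that set.

Functions below take values in $[-\infty,\infty)$, and $\log0=-\infty$. An upper semicontinuous function $u$ is a \emph{subsolution} of \eqref{HJ} if, for all $C^2$ functions $\varphi$, we have $\partial_t\varphi\le\log|\nabla\varphi|$ at each point with $t>0$ where $u-\varphi$ has a finite local maximum. A lower semicontinuous function is a \emph{supersolution} if the reverse inequality holds at finite local minima. A continuous function with both properties is a \emph{viscosity solution} \cite{CIL}.

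The natural behavior at infinity is
\begin{equation}\label{growth}
u(z,t)-(1-t)\log|z|-c(t)\underset{|z|\to\infty}{\longrightarrow}0,\qquad\text{locally uniformly in }t\in[0,1).
\end{equation}
A subsolution $u$ on $\CC\times[0,1)$ is said to be \emph{below} $u_0$ if $u(\cdot,0)\le u_0$ and if \eqref{growth} holds for the positive part of its left-hand side.

The next statement is the usual comparison principle, with a truncation which will allow $\mu_0$ to have atoms.

\begin{proposition}\label{comp}
Let $u$ be a subsolution and $v$ a supersolution on $Q=\overline{D(0,L)}\times[0,T]$, and let $K\in\mathbb R$. Assume that $u\le\max(v,-K)$ at all points of $Q$ where $t=0$, or $|z|=L$, or $v\le-K$. Then $u\le\max(v,-K)$ on $Q\cap\{t<T\}$.
\end{proposition}

\begin{proof}
Let $\tilde v=\max(v,-K)$. If the conclusion fails, then $\sup(u-\tilde v-\eta/(T-t))>0$ for some $\eta>0$. For $\varepsilon>0$, choose a point $(x,t,y,s)\in Q^2$ maximizing
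$$u(x,t)-\tilde v(y,s)-\frac{|x-y|^2+(t-s)^2}{2\varepsilon}-\frac\eta{T-t}.$$
Along a sequence $\varepsilon\to0$, the points $(x,t)$ and $(y,s)$ have a common limit. By semicontinuity, we have $t<T$ and $u>\tilde v$ at this limit. It is therefore interior to $Q$ and belongs to the open set $\{v>-K\}$. For small $\varepsilon$, the definitions give
$$\frac{t-s}\varepsilon+\frac\eta{(T-t)^2}\le\log\frac{|x-y|}\varepsilon\le\frac{t-s}\varepsilon,$$
which is impossible.
\end{proof}

\section{Randomizing the differentiation}\label{sec3}

Fix a sampling $(P_N)$, a number $\beta>0$ and a sequence $\sigma_N\in(0,1]$. The dependence on $N$ is mostly omitted from the notation. We set $f_0=P_N$. If $f_k$ has roots $z_{k,1},\dots,z_{k,N-k}$, step $k$ produces
\begin{equation}\label{step}
f_{k+1}=\frac1N\sum_{j=1}^{N-k}\xi_{k,j}\,f_{k,j},\qquad\text{where}\quad f_{k,j}(z)=\frac{f_k(z)}{z-z_{k,j}}.
\end{equation}
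The weights $\xi_{k,j}$ are independent. A \emph{schedule} assigns to each step, deterministically, one of the following types.
\begin{itemize}
\item \emph{Exact}: $\xi_{k,j}=1$, so that $f_{k+1}=f_k'/N$.
\item \emph{Gaussian}: $\xi_{k,j}=1+\sigma_Ng_{k,j}$, where $g_{k,j}$ is a standard complex Gaussian variable.
\item \emph{Gamma}: $\xi_{k,j}$ has the Gamma distribution with shape $\beta/2$ and mean $1$.
\end{itemize}
Steps of the last two types are called \emph{random}. Almost surely, $f_k$ has degree $N-k$. The schedule is \emph{noisy} if
\begin{enumerate}[(N1)]
\item step $0$ is random, and the longest run of exact steps has length $o(N)$;
\item $\log\sigma_N=o(N)$, and the number of Gamma steps is $o(N)$.
\end{enumerate}
For example, all steps may be Gaussian with $\sigma_N=e^{-\sqrt N}$. One may also use only $\lceil\log N\rceil$ evenly spaced Gamma steps.

Let $a_k$ be the leading coefficient of $f_k$, and let
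$$u_k=\frac1N\log|f_k|,\qquad G_k(z)=\frac1N\sum_j\frac1{z-z_{k,j}},\qquad E_k(z)=\frac1N\sum_j\frac{\xi_{k,j}-1}{z-z_{k,j}}.$$
Then
\begin{equation}\label{incr}
u_{k+1}-u_k=\frac1N\log|G_k+E_k|,\qquad|G_k|=|\nabla u_k|.
\end{equation}
Complex weights do not obey the Gauss--Lucas theorem, but they do so asymptotically.

\begin{lemma}\label{apriori}
For any schedule, almost surely, the following limits hold for all $T<1$, uniformly in $k\le TN$.
\begin{enumerate}[(a)]
\item $N^{-1}\log|a_k|-c(k/N)\to0$, and $\int_B|E_k|\to0$ for each disc $B$.
\item If $D(a,r)$ contains the support of $\mu_0$, then $N^{-1}\sum_j\log_+(|z_{k,j}-a|/r)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weights have bounded sixth moments. If $|b_j|\le1$ and the $b_j$ depend only on the previous steps, then
$$\EE\Big|\frac1N\sum_j(\xi_{k,j}-1)b_j\Big|^6=O(N^{-3}),$$
which is summable over $k\le N$ and over $N$. Taking $b_j=1$ gives $a_{k+1}/a_k=1-k/N+o(1)$, hence the first claim. In the same way $N^{-1}\sum_j|\xi_{k,j}-1|=O(1)$. Now split each term of $E_k(z)$ according to whether $|z-z_{k,j}|<\rho$ or not. The first part has integral $O(\rho)$. The integral of the modulus of the second part over $B$ has sixth moment $O(\rho^{-6}N^{-3})$, so it tends to zero uniformly in $k$. Letting $\rho\to0$ proves (a).

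For (b), we adapt Mahler's inequality \cite{M}. Take $a=0$, let $d=N-k$, and let $e_k(r)$ be the quantity in (b). Suppose that no root of $f_k$ has modulus $r$. Let $z_j^*=z_{k,j}$ if $|z_{k,j}|<r$, and $z_j^*=r^2/\overline{z_{k,j}}$ otherwise. For $|z|=r$, the number $z/(z-z_j^*)$ has real part at least $1/2$, and in the second case $z/(z-z_{k,j})=1-\overline{z/(z-z_j^*)}$. Comparing real and imaginary parts gives
$$|zG_k(z)|\le|G^*(z)|,\qquad\text{where}\quad G^*(z)=\frac1N\sum_j\frac z{z-z_j^*}.$$
On $\{|z|\ge r\}$ we have $\operatorname{Re}G^*\ge d/(2N)$, and $G^*(\infty)=d/N$. So the mean of $\log|G^*|$ on the circle $|z|=r$ is $\log(d/N)$. On this circle,
$$\log|z(G_k+E_k)|\le\log|G^*|+\frac{2r}{1-T}|E_k|.$$
By Jensen's formula, $N(e_{k+1}(r)-e_k(r))$ is the mean of the left-hand side minus $\log|a_{k+1}/a_k|$. It is therefore at most $o(1)$ plus $2r/(1-T)$ times the mean of $|E_k|$ on the circle. Choose $r_1<r_2$ such that $D(0,r_1)$ contains the support of $\mu_0$. We sum over $k$, integrate over $r\in[r_1,r_2]$ and use (a). Since $e_k$ is nonincreasing in $r$, we get $e_k(r_2)\le e_0(r_1)+o(1)=o(1)$.
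\end{proof}

Let $k_N/N\to t<1$. By Lemma \ref{apriori}, any subsequence has a further subsequence along which $N^{-1}\sum_j\delta_{z_{k_N,j}}$ converges to a measure $\nu$ of mass $1-t$, supported in the convex hull of the support of $\mu_0$. Along it, $u_{k_N}$ converges in $W^{1,1}_{\rm loc}$ to
$$v=U_\nu+c(t),$$
and the circle means converge locally uniformly in $(z,r)\in\CC\times(0,\infty)$. We call such a function $v$ a \emph{limit at time $t$}. There is a constant $C$, depending only on $\mu_0$, such that all limits satisfy
\begin{equation}\label{far}
|v(z)-(1-t)\log|z|-c(t)|\le C/|z|\qquad\text{for }|z|\ge C.
\end{equation}

The mean of $|G_k|$ on a disc of radius $r$ is at most $2/r$. By \eqref{incr} and the concavity of the logarithm, the mean of $u_{k+1}-u_k$ on this disc is at most $N^{-1}\log(2/r+o(1))$. Hence, if $v$ and $v'$ are limits at times $s\le t$, obtained along the same subsequence from indices $k_N\le k_N'$, then
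\begin{equation}\label{upper}
v'(z)\le M_v(z,r)+(t-s)\log(2/r)\qquad(z\in\CC,\ r>0).
\end{equation}

\section{Statement and proof of the main theorem}\label{sec4}

\begin{theorem}\label{main}
Let $\mu_0$ be any compactly supported probability measure on $\CC$. There is a largest subsolution of \eqref{HJ} below $U_{\mu_0}$. It has the form
$$u(z,t)=(1-t)\,U_{\mu_t}(z)+c(t),\qquad 0\le t<1,$$
where the $\mu_t$ are probability measures supported in the convex hull of the support of $\mu_0$. The lower semicontinuous envelope of $u$ is a supersolution. If $U_{\mu_0}$ is continuous, then $u$ is the unique viscosity solution which is continuous on $\CC\times[0,1)$, has initial value $U_{\mu_0}$ and satisfies \eqref{growth}. Moreover:
\begin{enumerate}[(i)]
\item For every sampling of $\mu_0$ and every noisy schedule, almost surely, the empirical measure of the roots of $f_{k_N}$ converges weakly to $\mu_t$ whenever $k_N/N\to t\in[0,1)$.
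\item For every sampling and every schedule, in particular for exact differentiation, almost surely, every limit point $\nu$ of these empirical measures satisfies $U_\nu\le U_{\mu_t}$.
\item Write $\mu_t=\Phi_t\mu_0$. The map $(t,\mu_0)\mapsto\Phi_t\mu_0$ is weakly continuous on measures supported in a given compact set, and $\Phi_{t'}\Phi_t=\Phi_{t+t'-tt'}$. If $U_{\mu_0}\le U_{\nu_0}+\kappa$ for a constant $\kappa$, then $U_{\Phi_t\mu_0}\le U_{\Phi_t\nu_0}+\kappa/(1-t)$.
\end{enumerate}
\end{theorem}

In the proof, we write $U_0=U_{\mu_0}$ and $M_0=M_{U_0}$. For a given realization of the weights, we define the upper semicontinuous function
$$\ou(z,t)=\limsup_{N\to\infty,\ z'\to z,\ k/N\to t}u_k(z').$$
The sub-mean value inequality shows that $\ou(z,t)$ is the maximum of $v(z)$ over all limits $v$ at time $t$. We let $\uu$ be the lower semicontinuous envelope, on $\CC\times[0,1)$, of the infimum of $v(z)$ over these limits. We will show that $\ou$ is a subsolution for every schedule, and that noise makes $\uu$ a supersolution.

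\subsection{Lemmas}

\begin{lemma}\label{sub}
For any schedule, almost surely, $\ou$ is a subsolution below $U_0$, and
\begin{equation}\label{ubar}
\ou(z,t)\le M_0(z,r)+t\log(2/r)\qquad(r>0).
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{ubar} follows from \eqref{upper} and gives $\ou(\cdot,0)\le U_0$. The behavior at infinity follows from \eqref{far}.

Suppose that $\ou-\varphi$ has a finite local maximum at $(z_0,t_0)$, where $t_0>0$, and that $\partial_t\varphi>\log|\nabla\varphi|$ there. We can assume that the maximum is strict and equal to $0$. Choose $\lambda>0$, a small closed disc $B$ centered at $z_0$, and a small closed interval $J$ centered at $t_0$, such that
$$\partial_t\varphi\ge\log(\lambda+|\nabla\varphi|)+\lambda\qquad\text{on }B\times J.$$
Let $A\ge1$ bound $\Delta\varphi$ on this set. For $k/N\in J$, define on $B$
$$\varphi_k=\varphi(\cdot,k/N),\qquad\chi_k=(u_k-\varphi_k+\varepsilon)_+.$$
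If $\varepsilon$ is small and $N$ is large, then $\chi_k\le2\varepsilon$, each $\chi_k$ vanishes near $\partial B$, and $\chi_k=0$ for the first index $k$. The function $u_k$ is harmonic near the support of $\chi_k$, so
$$\int|\nabla\chi_k|^2=\int\chi_k\,\Delta\varphi_k\le A\int\chi_k.$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{energy}
\int\chi_k|\nabla\chi_k|\le\sqrt{2\varepsilon A}\int\chi_k.
\end{equation}

By \eqref{incr}, the increment of $u_k-\varphi_k$ is at most
$$h=N^{-1}\log(\lambda+|G_k+E_k|)-(\varphi_{k+1}-\varphi_k),$$
and $\int_Bh^2=O(N^{-2})$. Where $\chi_k>0$, we have $|G_k|\le|\nabla\varphi_k|+|\nabla\chi_k|$, and therefore
$$Nh\le-\lambda+(|\nabla\chi_k|+|E_k|)/\lambda+o(1).$$
We now use $(x+h)_+^2\le x_+^2+2x_+h+h^2$, together with \eqref{energy} and Lemma \ref{apriori}(a). Uniformly in $k$,
$$\int\chi_{k+1}^2-\int\chi_k^2\le\frac2N\Big(-\lambda+\frac{\sqrt{2\varepsilon A}}\lambda\Big)\int\chi_k+o(1/N).$$
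The bracket is negative for small $\varepsilon$, so $\int\chi_k^2\to0$ uniformly. Hence every limit $v$ at time $t_0$ satisfies $v\le\varphi(\cdot,t_0)-\varepsilon$ almost everywhere on $B$, and then at $z_0$. This contradicts $\ou(z_0,t_0)=\varphi(z_0,t_0)$.
\end{proof}

The next two lemmas show that the size created by one random step is not lost during the later steps.

\begin{lemma}\label{weights}
Let $b\in\CC^d\setminus\{0\}$ and $Y=\sum_j\xi_jb_j$, where the $\xi_j$ are the weights of a random step. Let $s^2=\EE|Y|^2$. Then each moment of $\log(|Y|/s)$ is bounded by a constant depending only on its order and on $\beta$. For a Gaussian step, we also have $\EE\log|Y|\ge\log|\sum_jb_j|$.
\end{lemma}

\begin{proof}
The last claim follows from the rotational invariance of $Y-\EE Y$ and the subharmonicity of $\log|\cdot|$.

Let $\tau^2=\EE|Y-\EE Y|^2$. There are $C,\alpha>0$, depending only on $\beta$, such that $\PP(|Y|\le h\tau)\le Ch^\alpha$ for $0<h\le1$. This is clear in the Gaussian case. In the Gamma case, we can assume $\|\operatorname{Re}b\|_2^2\ge\|b\|_2^2/2$. With $\theta=\beta/2$,
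$$|\EE e^{iy\operatorname{Re}Y}|=\prod_j\big(1+y^2(\operatorname{Re}b_j)^2/\theta^2\big)^{-\theta/2}\le\big(1+y^2\tau^2/\beta\big)^{-\theta/2}.$$
The bound then follows from Esseen's inequality \cite{E}, which states that a real random variable $Z$ satisfies $\PP(|Z|\le h)\le Ch\int_{-1/h}^{1/h}|\EE e^{iyZ}|\,dy$.

Let $\varepsilon<1/4$. If $\tau\ge\sqrt\varepsilon\,s$, we obtain $\PP(|Y|\le\varepsilon s)\le C\varepsilon^{\alpha/2}$. Otherwise $|\EE Y|\ge s/2$, and Chebyshev's inequality bounds this probability by $16\varepsilon$. Since $\PP(|Y|\ge s/\varepsilon)\le\varepsilon^2$, the variable $\log(|Y|/s)$ has exponential tails.
\end{proof}

\begin{lemma}\label{mart}
For a noisy schedule, there is a sequence $\varepsilon_N\to0$ with the following property. Almost surely, for almost every $z$ and all $N\ge N_0(z)$, every random step $k$ and every $k'=k+m+1<N$ with $m\ge0$ satisfy
$$|f_{k'}(z)|\ge e^{-\varepsilon_NN}N^{-m-1}\max_j|f_{k,j}^{(m)}(z)|.$$
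\end{lemma}

\begin{proof}
Fix $z,k,k'$, and set $X_i=N^{-(k'-i)}f_i^{(k'-i)}(z)$ for $k\le i\le k'$. Then $X_{k'}=f_{k'}(z)$, and
$$X_{i+1}=\sum_j\xi_{i,j}b_{i,j},\qquad X_i=\sum_jb_{i,j},\qquad\text{where}\quad b_{i,j}=N^{-(k'-i)}f_{i,j}^{(k'-i-1)}(z).$$
Let $\EE_i$ be the expectation conditionally on the steps before $i$. If all the $b_{k,j}$ vanish there is nothing to prove. Otherwise, Lemma \ref{weights} shows that almost surely $X_i\ne0$ for all $i>k$, and that
$$\EE_k\log|X_{k+1}|\ge\log\max_j|b_{k,j}|+\log\sigma_N-C.$$
For $i>k$, it gives $\EE_i\log|X_{i+1}|\ge\log|X_i|$ at exact and Gaussian steps, and $\EE_i\log|X_{i+1}|\ge\log|X_i|-C$ at Gamma steps. By (N2),
$$\log|X_{k'}|\ge\log\max_j|b_{k,j}|-o(N)+\sum_{i=k}^{k'-1}\big(\log|X_{i+1}|-\EE_i\log|X_{i+1}|\big),$$
where the term $o(N)$ is deterministic. The last sum is a martingale whose increments have bounded moments. By Burkholder's inequality with exponent $24$, its modulus exceeds $N^{2/3}$ with probability $O(N^{-4})$. We conclude by a union bound over $k,k'$, the Borel--Cantelli lemma and Fubini's theorem.
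\end{proof}

The following deterministic lemma bounds the maximum in Lemma \ref{mart} from below. It does not require the roots to be separated from each other.

\begin{lemma}\label{pass}
Let $f$ be a polynomial of degree $d$ with nonzero roots $z_1,\dots,z_d$, and let $0\le m\le d-2$. Set $F(w)=f(w)/w^{m+1}$, and let $c_j$ be the coefficient of $w^m$ in $f(w)/(w-z_j)$. Assume that $|F|>A>0$ along some path from $0$ to $\infty$. Let $\rho\in(0,1/2)$ be such that $\rho\le|w-a|\le1/\rho$ whenever $|F(w)|=A$ and $a\in\{0,z_1,\dots,z_d\}$. Then, with an absolute constant $C$,
$$A\le Cd^2\log(1/\rho)\max_j|c_j|.$$
\end{lemma}

\begin{proof}
Let $\Pi$ be the Taylor polynomial of $f$ of order $m$ at $0$, and let $\psi=\Pi/f$. Then $\psi(w)=1+O(w^{m+1})$ at $0$, and $\psi(\infty)=0$. Expanding $1/(w-z_j)$ in powers of $w$ gives $c_j=-\Pi(z_j)/z_j^{m+1}$. The rational function
$$\frac{f\psi'}{w^m}=\frac{\Pi'-\Pi f'/f}{w^m}$$
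is regular at $0$, vanishes at infinity, and has at most simple poles at the roots. Computing the residues shows that it equals $\sum_jz_jc_j/(w-z_j)$. Equivalently,
\begin{equation}\label{identity}
\psi'(w)=\frac1{F(w)}\sum_{j=1}^dc_j\Big(\frac1{w-z_j}-\frac1w\Big).
\end{equation}

Let $\Omega$ be the component of $\{|F|>A\}$, in the Riemann sphere, which contains $0$ and $\infty$. The function $\psi$ is holomorphic near $\overline\Omega$. So $\psi(\Omega)$ is a bounded connected open set containing $0$ and $1$, whose boundary lies in $\psi(\partial\Omega)$. Each line $\{\operatorname{Re}=x\}$ with $0<x<1$ meets this boundary, so $\psi(\partial\Omega)$ has length at least $1$. By \eqref{identity},
$$1\le\frac{\max_j|c_j|}A\sum_{j=1}^d\int_{|F|=A}\Big(\frac1{|w-z_j|}+\frac1{|w|}\Big)|dw|.$$
The curve $\{|F|=A\}$ is bounded and real algebraic of degree at most $2d$. By Crofton's formula, its length in any disc of radius $r$ is $O(dr)$. A dyadic decomposition then bounds each integral by $O(d\log(1/\rho))$.
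\end{proof}

\begin{lemma}\label{super}
For a noisy schedule, almost surely, the following holds.
\begin{enumerate}[(a)]
\item Every limit $v'$ at a time $t>0$ satisfies $v'(z)\ge\inf_{r>0}(M_0(z,r)-t\log r)-2$ for almost every $z$.
\item For all $T<1$ and $L\ge1$ there is $R\ge1$ such that, for $|z|\le L$ and $0<t<T$,
$$\uu(z,t)\ge U_0(z)-t\log(2eR/t).$$
\item The function $\uu$ is a supersolution.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v'$ be a limit at time $t<T$, obtained from indices $k_N'$, and let $0\le s<t$. By (N1), we can choose random steps $k_N$ with $k_N/N\to s$, taking $k_N=0$ if $s=0$. Passing to a subsequence, we assume that $v_N:=u_{k_N}$ converges to a limit $v$ at time $s$, and that $u_{k_N'}\to v'$ almost everywhere. Let $\delta=t-s$ and $\delta_N=(k_N'-k_N)/N$. For a given point $z$, put
$$H_N(w)=v_N(w)-\delta_N\log|w-z|,\qquad h_N(r)=M_{v_N}(z,r)-\delta_N\log r.$$

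\emph{The path inequality.} For almost every $z$ and every real $\ell$, we claim the following: if, for all large $N$, there is a path from $z$ to $\infty$ on which $H_N\ge\ell-o(1)$, then
\begin{equation}\label{path}
v'(z)\ge\ell+\delta\log\delta-\delta.
\end{equation}
For almost every $z$ and for large $N$, all roots of $f_{k_N}$ are at a distance from $z$ between $e^{-N}$ and $e^N$. The lower bound comes from the Borel--Cantelli lemma for Lebesgue measure, and the upper bound from Lemma \ref{apriori}(b). We apply Lemma \ref{pass} to $f_{k_N}(z+\cdot)$, with $m+1=k_N'-k_N$, $A=e^{N\ell'}$ for a fixed $\ell'<\ell$, and $\rho=e^{-N^3}$. This value of $\rho$ is allowed. Indeed, the factorization of $F$ shows that $\log|F(w)|\ge N^3-O(N^2)$ if $|w|\le\rho$ or $|w|\ge1/(2\rho)$, and that $\log|F(w)|\le-N^3+O(N^2)$ within distance $\rho$ of a root. Lemma \ref{mart} and Stirling's formula now give \eqref{path}.

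\emph{Three kinds of paths.} If $w=z+re^{i\phi}$ and a root is $z+r_je^{i\phi_j}$, their distance is at least $\max(r,r_j)|\sin(\phi-\phi_j)|$. The mean of $\log|\sin|$ is $-\log2$. Hence there is a ray from $z$, which we call \emph{good}, on which
$$H_N(w)\ge h_N(|w-z|)-\log2.$$
Similarly, the mean of $\log|r'-r_j|$ over $r'\in[r,2r]$ is at least $\log\max(r,r_j)-4$. So for each $r>0$ there is a \emph{good circle} centered at $z$, with radius in $[r,2r]$, on which
$$H_N\ge h_N(r)-5.$$

By Lemma \ref{apriori}, for large $N$ we have $h_N(r)\ge(1-T)\log r-2$ for all $r\ge1$. We also have $v_N\le C_L$ on $D(0,L+2)$, where $C_L$ depends only on $L$ and $\mu_0$. Choose $R\ge1$ with $(1-T)\log R\ge C_L+7$. Let $|z|\le L+1$, $w_0\in D(z,1)$ and $a<v_N(w_0)$. By the maximum principle, the component of $\{v_N>a\}$ containing $w_0$ is unbounded. We follow it until we reach a good circle with radius in $[R,2R]$, then follow this circle to the good ray, and then follow the ray to infinity. This gives an \emph{escape path} from $w_0$ to $\infty$, on which
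\begin{equation}\label{escape}
H_N\ge a-\delta_N\log(2R).
\end{equation}

\emph{Proof of (a).} Take $s=0$, and let $z$ not be an atom of $\mu_0$. The derivative of $h_N$ with respect to $\log r$ is the proportion of roots in $D(z,r)$ minus $\delta_N$. So $h_N$ is nonincreasing on a fixed interval $(0,\rho]$ for large $N$. It converges locally uniformly on $(0,\infty)$, and it is uniformly large near infinity. Hence $\inf h_N\to\inf_r(M_0(z,r)-t\log r)$. We apply \eqref{path} to the good ray, and note that $\log2+t-t\log t<2$.

\emph{Proof of (b).} Take $s=0$. Let $|z_0|\le L$ with $U_0(z_0)>-\infty$, and suppose that $t\ge t_1>0$. Since $z_0$ is not an atom, there is $\rho<1/2$, depending only on $\mu_0,z_0,t_1$, such that
$$\mu_0\big(\overline{D(z_0,2\rho)}\big)<t_1,\qquad t_1\log(1/\rho)>7.$$
Let $z\in D(z_0,\rho/2)$. For large $N$, the function $h_N$ is nonincreasing on $(0,\rho]$. Moreover $h_N(\rho)>U_0(z_0)+5$, because $M_0(z,\rho)\ge M_0(z_0,\rho)-\log2\ge U_0(z_0)-\log2$. Thus $H_N\ge U_0(z_0)$ on a good circle with radius in $[\rho,2\rho]$, and on the part of the good ray inside it.

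Let $a<U_0(z_0)$. The mean of $v_N$ on $D(z_0,\rho/2)$ is eventually larger than $a$, so this disc contains a point $w_0$ with $v_N(w_0)>a$. The escape path from $w_0$ crosses the small good circle. We thus have a path from $z$ to $\infty$ satisfying \eqref{escape}. By \eqref{path},
$$v'\ge U_0(z_0)-t\log(2eR/t)$$
almost everywhere on $D(z_0,\rho/2)$, and then everywhere on it. Since $\rho$ does not depend on $v'$ or on $t\ge t_1$, this proves (b).

\emph{Proof of (c).} Suppose that $\varphi\le\uu$ near $(z_0,t_0)$, with equality at this point, where $0<t_0<T$ and $|z_0|\le L$. We can assume $\nabla\varphi(z_0,t_0)\ne0$. Let $\mathbf e$ be the unit vector in this direction, and let $0<p<|\nabla\varphi(z_0,t_0)|$. Choose $r_0<1$ such that $\varphi\le\uu$ and $\partial_{\mathbf e}\varphi\ge p$ within distance $3r_0$ of $(z_0,t_0)$. Take $s=t_0-\delta_0$ and $|t-t_0|<\delta_0$, with $\delta_0$ small. Then $v\ge\varphi(\cdot,s)$ on $D(z_0,2r_0)$.

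Since $v_N\to v$ in $W^{1,1}_{\rm loc}$, along a further subsequence the convergence is locally uniform on almost every line parallel to $\mathbf e$. So for almost every $z\in D(z_0,r_0)$, uniformly in $r\in[0,r_0]$,
$$v_N(z+r\mathbf e)\ge\varphi(z,s)+pr-o(1).$$
The minimum of $pr-\delta\log r$ over $r>0$ is $\delta-\delta\log(\delta/p)$. On the segment $[z,z+r_0\mathbf e]$ we therefore have
$$H_N\ge\ell-o(1),\qquad\text{where}\quad\ell=\varphi(z,s)+\delta-\delta\log(\delta/p).$$
On an escape path from $z+r_0\mathbf e$, we have $H_N\ge\varphi(z,s)+pr_0-\delta\log(2R)-o(1)$. This exceeds $\ell$ when $\delta_0$ is small enough. By \eqref{path},
$$v'(z)\ge\varphi(z,s)+(t-s)\log p$$
for almost every $z\in D(z_0,r_0)$, and then for all such $z$. This holds for all limits at times close to $t_0$, so
$$\varphi(z_0,t_0)=\uu(z_0,t_0)\ge\varphi(z_0,t_0-\delta_0)+\delta_0\log p.$$
Letting $\delta_0\to0$ and then $p\to|\nabla\varphi(z_0,t_0)|$ proves (c).
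\end{proof}

\subsection{End of proof of Theorem \ref{main}}
Let $\ou$ come from any sampling of $\mu_0$ and any schedule. Let $\uu$ come from a possibly different sampling and a noisy schedule. In both cases, we take a realization for which the lemmas hold. The potential $U_0$ may be discontinuous and unbounded, so we compare $\ou$ with a shift of $\uu$ in time.

Fix $T<1$, a small $\delta>0$, and $K\ge3+4/\delta$. We first show that, for $t\le T$,
\begin{equation}\label{atoms}
\uu(z,t+\delta)\le-K\quad\Longrightarrow\quad\ou(z,t)\le-K.
\end{equation}
If the left-hand side holds, Lemma \ref{super}(a) gives $z_i\to z$, $t_i\to t+\delta$ and $r_i>0$ with
$$M_0(z_i,r_i)-t_i\log r_i\le3-K.$$
Since $M_0(\cdot,r)\ge\log r$, we have $\log r_i\le3-K$, and we can assume $r_i\to r$. If $r>0$, then \eqref{ubar} gives
$$\ou(z,t)\le3-K+\delta\log r+\log2\le-K.$$
If $r=0$, then for each $\rho<1$ and large $i$,
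$$t_i\log r_i\ge M_0(z_i,r_i)\ge\mu_0(D(z,2\rho))\log r_i+\log\rho.$$
This forces $\mu_0(\{z\})\ge t+\delta$. Letting the radius tend to zero in \eqref{ubar} then gives $\ou(z,t)=-\infty$. This proves \eqref{atoms}.

For large $L$, by \eqref{far} and Lemma \ref{super}(b), we have
\begin{equation}\label{shift}
\ou(z,t)\le\uu(z,t+\delta)+2C/L+\omega_L(\delta)
\end{equation}
at the points of $\overline{D(0,L)}\times[0,T]$ where $t=0$ or $|z|=L$. Here $\omega_L(\delta)\ge0$ tends to zero with $\delta$, for fixed $L$. By Lemmas \ref{sub} and \ref{super}(c) and by \eqref{atoms}, Proposition \ref{comp} applies to the two sides of \eqref{shift}. Letting $K\to\infty$, we obtain \eqref{shift} for all $|z|\le L$ and $t<T$.

Let $v$ be a limit at time $t$ of the noisy dynamics. Along a further subsequence, performing $\lfloor\delta N\rfloor$ more steps gives a limit at time $t+\delta$. By \eqref{upper} and \eqref{shift},
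$$\ou(z,t)\le M_v(z,r)+\delta\log(2/r)+2C/L+\omega_L(\delta).$$
Letting $\delta\to0$, then $L\to\infty$ and $r\to0$, we get
\begin{equation}\label{final}
\ou(\cdot,t)\le v.
\end{equation}
We first apply \eqref{final} when the two dynamics are the same. It shows that all limits at time $t$ of a noisy dynamics equal its $\ou(\cdot,t)$. Applied to two noisy dynamics, it shows that this function depends only on $\mu_0$ and $t$. We call it $u(\cdot,t)$, and it defines $\mu_t$. This proves (i), and \eqref{final} also gives (ii). The function $u$ is a subsolution below $U_0$, it satisfies \eqref{growth}, and its lower semicontinuous envelope $\uu$ is a supersolution.

Suppose now that $U_0$ is continuous. By Lemma \ref{super}(b), $\uu$ is locally bounded below and $\uu(\cdot,0)\ge U_0$. We apply Proposition \ref{comp} to $u$ and $\uu+\eta$, where $\eta>0$, with $L$ and $K$ large. This gives $u\le\uu$, so $u$ is a continuous viscosity solution. The same argument shows that every subsolution below $U_0$ is at most $u$, and that the solution is unique.

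Next, let $\mu_0^i\to\mu_0$ with supports in a fixed compact set, and let $t_i\to t$. Fix a noisy schedule and a metric for weak convergence. By (i), we can choose increasing degrees $N_i$ and polynomials $P_{N_i}$, with roots in a fixed compact set, with two properties. The empirical measure of $P_{N_i}$ is within $1/i$ of $\mu_0^i$. With probability at least $1/2$, the empirical measure after $\lfloor t_iN_i\rfloor$ steps is within $1/i$ of $\Phi_{t_i}\mu_0^i$. These polynomials are part of a sampling of $\mu_0$, so (i) gives $\Phi_{t_i}\mu_0^i\to\Phi_t\mu_0$. This proves the continuity in (iii).

For general $\mu_0$, let $u^\varepsilon$ correspond to the convolution of $\mu_0$ with the uniform distribution on $D(0,\varepsilon)$. Its initial value is continuous and at least $U_0$. Hence any subsolution below $U_0$ is at most $u^\varepsilon$. By the continuity just proven, $u^\varepsilon(\cdot,t)\to u(\cdot,t)$ in $L^1_{\rm loc}$, and the sub-mean value inequality gives $\limsup_{\varepsilon\to0}u^\varepsilon\le u$. So $u$ is the largest subsolution below $U_0$.

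If $U_{\mu_0}\le U_{\nu_0}+\kappa$, then $\kappa\ge0$ and $u-\kappa$ is a subsolution below $U_{\nu_0}$. This gives the inequality in (iii). Finally, if $U_0$ is continuous, then
$$(z,t')\mapsto\frac{u(z,t+t'-tt')-c(t)}{1-t}-t'\log(1-t)$$
is a continuous viscosity solution with initial value $U_{\mu_t}$, and it satisfies \eqref{growth}. By uniqueness, $\Phi_{t'}\Phi_t\mu_0=\Phi_{t+t'-tt'}\mu_0$. This identity extends to all $\mu_0$ by continuity. \qed

\section{Discussion}\label{sec5}

Galligo, Najnudel and Vu \cite{GNV2} contrast the real line, where differentiation is monotone and Lipschitz, with the plane, where root sets have no natural order. Theorem \ref{main}(iii) provides a substitute at the macroscopic level: the flow preserves the order of potentials, and it is nonexpansive for the uniform distance between the functions $u$. In one dimension, viscosity solutions were used by Bertucci and Pesce \cite{BeP}, for a different, nonlocal equation satisfied by the distribution function of the roots.

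The role of the noise can be described as follows. Cauchy's formula bounds a high derivative of $f$ at $z$ by the mountain pass value of $|f(w)|/|w-z|^{m+1}$ between $z$ and $\infty$. For exact derivatives, cancellations can make the true value much smaller, as for $z^N-1$. Lemmas \ref{mart} and \ref{pass} show that one random step excludes these cancellations. Since the noise is renewed at all times, the mountain pass bound can be restarted at all times. This is analogous to the theorem of Wei \cite{W}, who showed that iterating the minimax solution of a non-convex Hamilton--Jacobi equation over short time intervals gives the viscosity solution. We do not use that theorem.

Several tools in the proof are borrowed. The envelopes $\ou$ and $\uu$ follow the method of Barles and Perthame \cite{BP}, and Proposition \ref{comp} uses the standard doubling of variables \cite{CIL}. Anti-concentration of the weights was already the main tool in \cite{GNV1}, where a loss of order $\log N$ is allowed at each step. In Lemma \ref{mart}, the loss is bounded for Gamma steps. It vanishes for Gaussian steps, by the classical subharmonicity property of analytic martingales. The computation leading to \eqref{identity} is related to the Wronskian argument in the Mason--Stothers theorem. The good rays and circles are elementary estimates of Cartan type.

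\section{Examples and prospective}\label{sec6}

\subsection{Rotationally invariant measures}
With noise, formula \eqref{HK} holds for every sampling, including the roots of unity.

\begin{proposition}
If $\mu_0$ is rotationally invariant, then $\mu_t$ is the distribution of \eqref{HK}.
\end{proposition}

\begin{proof}
Both sides are weakly continuous in $\mu_0$, so we can assume that $q$ is continuous and bounded away from $0$. The normalized potential of \eqref{HK} is the continuous function
$$W(z,t)=\int_t^1\log\max\big(|z|,(1-t/x)q(x)\big)\,dx+c(t),$$
which satisfies \eqref{growth} and has initial value $U_{\mu_0}$. For $z\ne0$, it is the maximum over $s\in[t,1]$ of
$$W_s(z,t)=(s-t)\log|z|+\int_s^1\log\big((1-t/x)q(x)\big)\,dx+c(t).$$
For $s>t$, we have $\partial_tW_s=\log((s-t)/|z|)=\log|\nabla W_s|$. For $t>0$, the function $(1-t/x)q(x)$ increases strictly from $0$ on $[t,1]$, so the maximizer is unique and larger than $t$. Hence $W$ is a $C^1$ solution of \eqref{HJ} for $z\ne0$ and $t>0$.

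At the origin, direct computation gives
$$W(z,t)=W(0,t)+\frac t{q(t)}|z|+o(|z|),\qquad\partial_tW(0,t)=\log\frac t{q(t)}.$$
So no test function touches $W$ from above there. A test function touching from below satisfies $\log|\nabla\varphi|\le\log(t/q(t))=\partial_t\varphi$. Thus $W$ is a viscosity solution, and $W=u$.
\end{proof}

\subsection{Real roots}
Let $\mu_0$ be supported in $\mathbb R$. Take a real-rooted sampling, and a noisy schedule made of exact steps and $o(N)$ Gamma steps. All roots stay real. By interlacing, a Gamma step and an exact step applied to the same polynomial of degree $d$ give empirical measures at L\'evy distance at most $1/(d-1)$. By \cite[Theorem 2.1]{GNV2}, differentiation in degree $d$ is $d/(d-1)$-Lipschitz for this distance. After $\lfloor tN\rfloor$ steps, the noisy and exact dynamics are therefore at distance $o(1)$. Hence $\mu_t$ is the free convolution power $\mu_0^{\boxplus1/(1-t)}$, dilated by $1-t$. The flow $\Phi_t$ thus extends free convolution powers continuously to all compactly supported measures in the plane.

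\subsection{Exact differentiation can follow a different flow}
In the two previous cases, well-chosen samplings follow $\Phi_t$ without any noise. This is false in general. Let $\mu_0$ be the probability measure on the circle $\{|z-1|=2|z|\}$ with potential
$$U_0(z)=\max\big(\log|z|,\ \log|z-1|-\log2\big).$$
It is the limiting distribution of the roots of $z^N-2^{-N}(z-1)^N$.

\begin{theorem}\label{counter}
For every sampling of this measure, every limit point $\nu$ of the empirical measures of the roots of $P_N^{(\lfloor N/2\rfloor)}$ satisfies $U_\nu(1/5)<U_{\mu_{1/2}}(1/5)$. In particular, $\nu\ne\mu_{1/2}$.
\end{theorem}

\begin{proof}
Let $\ell=\frac12\log\frac25-\frac12$. The functions
$$u_A=(1-t)\log|z|+c(t),\qquad u_B=(1-t)\log|z-1|-\log2+c(t)$$
are subsolutions below $U_0$, so $u\ge\max(u_A,u_B)$. At $(z,t)=(1/5,1/2)$, both are equal to $\ell$, and their gradients are $(5/2,0)$ and $(-5/8,0)$. If $u(1/5,1/2)=\ell$, then $\varphi=\frac9{10}u_A+\frac1{10}u_B$ touches $u$ from below at this point, where
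$$e^{\partial_t\varphi}=\tfrac52\cdot4^{-1/10}<\tfrac52\cdot\tfrac78=|\nabla\varphi|.$$
The inequality holds because $8^5<2\cdot7^5$. This contradicts the supersolution property, so $u(1/5,1/2)>\ell$.

Let $\Gamma$ be the circle with diameter $[-3/5,2/5]$, and let $v$ be a limit at time $1/2$ of exact differentiation. By \eqref{ubar} at time $0$ and the continuity of $U_0$, we have $N^{-1}\log|P_N|\le U_0+o(1)$ uniformly on $\Gamma$. Cauchy's formula, applied at points close to $1/5$, gives
$$v(1/5)\le\max_{w\in\Gamma}\Big(U_0(w)-\tfrac12\log|w-\tfrac15|\Big)+\tfrac12\log\tfrac12-\tfrac12.$$
On $\Gamma$, the quantities $|w|^2$, $|w-1|^2$ and $|w-1/5|^2$ are affine functions of $\operatorname{Re}w$. Hence
$$\exp\Big(4U_0(w)-2\log|w-\tfrac15|\Big)=\frac{\max(|w|^4,\ |w-1|^4/16)}{|w-1/5|^2}$$
is a convex function of $\operatorname{Re}w$. It equals $16/25$ at both $w=2/5$ and $w=-3/5$. We get $v(1/5)\le\ell$, which proves the theorem.
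\end{proof}

The theorem applies in particular to i.i.d.\ roots. It shows that the limits $N\to\infty$ and $\sigma\to0$ do not commute, whatever the sampling. The same proof works if only step $0$ is random. Randomness in the initial data therefore cannot replace a noise which is renewed along the evolution.

\subsection{The size of the noise}
Take $P_N=z^N-1$. If step $0$ is exact, all later roots are at the origin, so the first condition in (N1) is needed. Suppose now that all steps are Gaussian, with $\sigma_N=e^{-aN}$ for some $a>0$. On a circle $|z|=r$ with $e^{-a}<r<1$, we have $f_1=z^{N-1}+O(\sigma_N)$ almost surely. By Rouch\'e's theorem, all roots of $f_1$ are eventually in $D(0,r)$. By the proof of Lemma \ref{apriori}(b), all later limits are supported in $\overline{D(0,r)}$. The support of \eqref{HK} has radius $1-t$, so Theorem \ref{main}(i) fails for $t<1-e^{-a}$. The condition $\log\sigma_N=o(N)$ is therefore sharp.

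\subsection{Gamma weights at every step}
When all steps are Gamma steps, we obtain only the upper bound (ii) of Theorem \ref{main}. The lower bound uses that the losses in Lemma \ref{mart} add up to $o(N)$, and we have not proven this for real weights at a positive proportion of the steps. We conjecture that the limit is still $\mu_t$, for every $\beta\in(0,\infty)$. By Theorem \ref{counter}, the hydrodynamic limit in the plane would then be different for finite $\beta$ and for exact differentiation, whereas the two coincide on the real line \cite{GN}.

\end{document}
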